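\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\hA}{\widehat{\mathbf A}}
\newcommand{\oA}{\overline{\mathbf A}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Superdiffusion of non-symmetric random walks\\ on Penrose tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of non-symmetric random walks on Penrose tilings whose transition probability and invariant measure are given by rotation invariant local rules. The homological direction of such a walk is a single real number $\gamma_p$. If $\gamma_p=0$, the usual central limit theorem holds, as on a crystal lattice. If $\gamma_p\neq0$, the walk has no drift but is superdiffusive: it converges to Brownian motion on the scale $n^{1/2}(\log n)^{1/4}$, with an explicit variance that depends on the walk only through $|\gamma_p|$. We prove functional and local central limit theorems in both cases. They hold for every Penrose tiling, uniformly in the starting point, and the asymmetry need not be small.

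\medskip\noindent
{\bf Keywords:} Penrose tiling, non-symmetric random walk, homological direction, superdiffusion, central limit theorem, renormalization.
\end{abstract}

\section{Introduction}
Let $p(x,y)$ be the transition probability of a random walk $\{w_n\}$ on a locally finite graph, and let $m$ be an invariant measure. The failure of symmetry is recorded by the \emph{current}
\begin{equation}\label{current}
j(x,y)=m(x)p(x,y)-m(y)p(y,x),
\end{equation}
which is a $1$-cycle because $m$ is invariant. For a periodic walk on a crystal lattice, $j$ descends to the finite quotient graph, where it is called the \emph{homological direction}. Building on Kotani--Sunada \cite{KS}, Ishiwata, Kawabi and Kotani \cite{IKK} showed that it never changes the size of the fluctuations. Once a linear drift is removed, the functional central limit theorem (CLT) and the local central limit theorem (LCLT) hold on the scale $\sqrt n$. Limit theorems were later obtained on nilpotent covering graphs \cite{IKN} and, for arbitrary drift, on nilpotent Lie groups \cite{BB}. All these results rest on a cocompact group action.

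It is natural to ask what survives on a quasicrystal, which has finitely many local patterns of each size but no period. For the simple random walk on the Penrose tiling, Telcs \cite{Te} and Bartha--Telcs \cite{BT} proved the usual invariance principle. The purpose of this paper is to show that non-symmetric walks behave differently, and that the homological direction decides how. For the walks considered here it is a real number $\gamma_p$, and if $\gamma_p\ne0$ then
\begin{equation}\label{msd}
\mathbb E_x|w_n-x|^2\sim 2|\gamma_p|\;n\,\sqrt{\frac{2\log n}{3\sqrt5\,\log\tau}},
\qquad \tau=\frac{1+\sqrt5}{2}.
\end{equation}
This happens already for a nearest neighbor rule that looks only at the tiles around the walker (Section 7).

The source of (\ref{msd}) is the height function of the Penrose tiling. It was introduced by Sutherland \cite{Su} and used by Kalugin--Katz \cite{KK} to describe quantum ground states. Its variance on a region of size $r$ is of order $\log r$ (see Mac\'e et al.\ \cite{Ma}). The current of our walk has a stream function equal to $\gamma_p$ times this height, up to a bounded term. So the $H_{-1}$ condition of the general CLT of Kozma--T\'oth \cite{KT} just fails.

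The closest earlier results concern diffusions in \emph{random} incompressible flows with a log-correlated stream function. There the order $t\sqrt{\log t}$ was established in \cite{TV,CHT,CMOW} with increasing precision, and Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved a quenched invariance principle. See \cite{Man} for a random lattice model, and \cite{AV} for anomalous diffusion in deterministic flows built from widely separated scales. The proof in \cite{ABK} assumes that the stream function is a sum of independent, sign-symmetric layers of finite range. None of this is available on a Penrose tiling, where each scale determines all larger ones.

From \cite{ABK} and Armstrong--Kuusi \cite{AK} we take the coarse-grained matrices, the pigeonhole search for a scale of small contrast, and the idea of a recursion for the diffusivity. We run this scheme on the supertiles. The height turns out to be an exact martingale for the supertile hierarchy, and the Perron--Frobenius theorem replaces independence. Since supertiles are triangles, both gradients and fluxes can be glued from piecewise affine functions. As a result only \emph{upper} bounds on the matrices need to be propagated, and their errors are summable over all scales.

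In Section 2 we state the results, and Section 3 collects preliminaries. Section 4 contains the renormalization argument. We prove the CLTs in Section 5 and the LCLT in Section 6, and give examples in Section 7. Throughout, $C$ and $c$ are positive constants that depend only on the walk and may change from line to line.

\section{Statement of the main results}
A \emph{Robinson triangle} has labelled vertices $(A,B,C)$ with $|AB|=|AC|=1$. It is \emph{thin} if $|BC|=1/\tau$ and \emph{thick} if $|BC|=\tau$. The side $AB$ carries a single arrow, which points to $B$ in a thin triangle and to $A$ in a thick one. The side $AC$ carries a double arrow pointing to $C$. Reflection in $BC$ produces the two Penrose rhombi.

Fix any Penrose tiling, that is, an edge-to-edge tiling of $\R^2$ by these rhombi with matching arrows. Let $\T$ be its subdivision into Robinson triangles, and let $V$ be the vertex set. A function on vertices, oriented edges or triangles is \emph{local} if, for some fixed radius, its value depends only on the patch of that radius around the argument, up to translation and rotation. Invariance under reflections is not required.

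Let $p$ be a transition probability on $V$ with $p(x,y)=0$ unless $y=x$ or $xy$ is an edge of $\T$. We write $Lu(x)=\sum_yp(x,y)u(y)$, and $p(n,x,y)$ for the $n$-step transition probability. We assume:
\begin{itemize}
\item[(A1)] $p$ is local, and $p(x,y)+p(y,x)>0$ for every side $xy$ of a rhombus.
\item[(A2)] $p$ has a positive local invariant measure $m$.
\end{itemize}
We normalize $m$ to have mean mass $1$ per unit area. On a crystal lattice the analogue of (A2) is automatic. Here it is an assumption, satisfied for instance by every doubly stochastic rule, and we do not treat walks without it.

For a function $\psi$ on triangles, let $\partial\psi(x,y)$ be its value on the left of the oriented edge $xy$ minus its value on the right. Put $j_0(x,y)=1=-j_0(y,x)$ if $xy$ carries a double arrow (in either direction) and has a thin rhombus on its left and a thick one on its right. On all other edges put $j_0=0$. Lemma \ref{height} shows that $j_0$ is a cycle and is not the boundary of a local function.

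We use one topological fact: \emph{the space of local real $1$-cycles, modulo boundaries of local functions, is one-dimensional}. Indeed, by Walton's duality theorem \cite{W1} it is the first \v Cech cohomology of the Penrose hull modulo rotations, which is $\R$ (see \cite{BDHS} and \cite[Sections 1 and 3]{W2}). Hence the current (\ref{current}) can be written as
\begin{equation}\label{gamma}
j=\gamma_p\,j_0+\partial(\text{a local function})
\end{equation}
for a unique $\gamma_p\in\R$. We call $\gamma_p$ the \emph{homological direction} of the walk.

\begin{tm}\label{T1}
Suppose $\gamma_p\ne0$, and put
\[
r_n^2=|\gamma_p|\,n\Big(\frac{2\log n}{3\sqrt5\,\log\tau}\Big)^{1/2}.
\]
For every sequence $x_n\in V$, the process $\big((w_{\lfloor nt\rfloor}-x_n)/r_n\big)_{t\ge0}$ under $\mathbb P_{x_n}$ converges in law, locally uniformly in $t$, to standard Brownian motion in $\R^2$. All moments at time $1$ converge as well. In particular, (\ref{msd}) holds uniformly in $x$.
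\end{tm}

\begin{tm}\label{T2}
Suppose $\gamma_p=0$. Then the same convergence holds with $r_n^2=2D_\infty n$ for some constant $D_\infty\in(0,\infty)$.
\end{tm}

For the LCLT, suppose that $p(x,y)>0$ for both orientations of every side of a rhombus. The period $K$ is then $2$ if the walk always moves along these sides, which form a bipartite graph, and $1$ otherwise. We call $(n,x,y)$ \emph{admissible} if $K=1$, or if $K=2$ and $n$ has the parity of the distance from $x$ to $y$ in that graph.

\begin{tm}\label{T3}
Under this assumption, and with $r_n$ as in Theorem \ref{T1} or \ref{T2},
\[
2\pi r_n^2\,p(n,x,y)\,m(y)^{-1}-K\exp\Big(-\frac{|y-x|^2}{2r_n^2}\Big)\longrightarrow0
\]
as $n\to\infty$, uniformly over all $x,y$ for which $(n,x,y)$ is admissible.
\end{tm}

From now on we write $\gamma=\gamma_p$ and $\sigma^2=1/(3\sqrt5)$.

\section{Preliminaries}
\subsection{Supertiles and the height function}
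We recall standard facts; see \cite[Chapter 6]{BG}. There are nested edge-to-edge triangulations $\T=\T_0,\T_1,\dots$ such that each $\tau^{-k}\T_k$ again comes from a Penrose tiling. A tile $(A,B,C)$ of $\T_{k+1}$ has the following children in $\T_k$.
\begin{itemize}
\item If it is thin, put $B'=A+(B-A)/\tau$. The children are the thin tile $(C,B',B)$ and the thick tile $(B',C,A)$.
\item If it is thick, put $A'=B+(A-B)/\tau$ and $C'=B+(C-B)/\tau$. The children are the thick tiles $(C',C,A)$, $(A',C',B)$ and the thin tile $(C',A',A)$.
\end{itemize}
Every finite patch, and its rotation by $36^\circ$, occurs with bounded gaps.

We write $\av F_U$ for the mean of $F$ over $U$, and $[F]_k$ for the function equal to $\av F_T$ on each $T\in\T_k$. The symbol $\avg_{T\subset S}$ denotes the area-weighted average over the tiles $T\in\T_k$ in $S$.

The \emph{type} of $T\in\T_k$ is the patch formed by $T$ and the tiles of $\T_k$ meeting it, rescaled by $\tau^{-k}$ and taken up to translation. There are finitely many types. The type of a tile determines those of its children, and this substitution is primitive. By the Perron--Frobenius theorem, there is a positive stationary probability vector $\pi$ such that
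\begin{equation}\label{PF}
\avg_{T\subset S}{\bf 1}\{T\text{ has type }\mathfrak t\}=\big(1+O(e^{-cM})\big)\pi(\mathfrak t)\qquad(S\in\T_{k+M}).
\end{equation}
By uniqueness, $\pi$ is invariant under rotation by $36^\circ$.

Share each mass $m(x)$ equally among the triangles at $x$. By (\ref{PF}), the resulting density has mean $1+O(e^{-c\ell})$ on every tile of $\T_\ell$. The Poincar\'e inequality on these tiles gives
\begin{equation}\label{mass}
\Big|\sum_x m(x)v(x)-\int v\Big|\le Ce^{-c\ell}\|v\|_{L^1}+C\tau^\ell\|\nabla v\|_{L^1}
\end{equation}
for finitely supported $v$. Here and below, functions on $V$ are extended affinely to each triangle of $\T$.

We need the height statistics of \cite{Su,Ma} in the following martingale form.

\begin{lm}\label{height}
There is a function $h$ on $\T$ such that $\partial h-j_0$ is the boundary of a local function and the averages $h_k=[h]_k$ have the following properties.
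\begin{itemize}
\item[\rm(1)] Up to an additive constant, $(-1)^kh_k$ is the function $h$ of the tiling $\tau^{-k}\T_k$. In particular, its jumps between adjacent tiles are bounded.
\item[\rm(2)] $(-1)^k(h_k-h_{k+1})$ is bounded, and on each $S\in\T_{k+1}$ it is determined by the shape of $S$.
\item[\rm(3)] $\av{(h_k-h_{k+M})^2}_S=\sigma^2M+O(1)$ for $S\in\T_{k+M}$. In particular, $h$ is unbounded.
\end{itemize}
\end{lm}
{\bf Proof.} Let $H:V\to\R$ increase by $1$ along single arrows and be constant along double arrows. These increments sum to zero around each rhombus, so $H$ exists. For $T=(A,B,C)\in\T$ put $h^\circ(T)=(H(A)+H(B))/2$. This equals $H(A)+\frac12$ on thin tiles and $H(A)-\frac12$ on thick ones. It does not jump across single arrows or diagonals, and therefore $\partial h^\circ=j_0$.

Now let $S=(A,B,C)\in\T_1$. The subdivision rule gives
\begin{align*}
&H(B')=H(A),\quad H(B)=H(C)=H(A)-1&&(S\text{ thin}),\\
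&H(C')=H(A),\quad H(A')=H(B)=H(A)+1,\quad H(C)=H(A)-1&&(S\text{ thick}).
\end{align*}
So $g(S):=(H(A)+H(B))/2$ equals $H(A)-\frac12$ for thin $S$ and $H(A)+\frac12$ for thick $S$. It does not jump across single arrows or diagonals of $\T_1$. Thus $-g$ is the function $h^\circ$ of $\T_1$, up to a constant. Moreover $h^\circ(T)=g(S)$ for each child $T$ of $S$, except that $h^\circ=g(S)-1$ on the child $(C',C,A)$.

Let $\omega=-1/(6\tau)$ on thin tiles and $\omega=\sqrt5/(6\tau)$ on thick tiles. Put $h=h^\circ+\omega$ on $\T$ and $\tilde h=g-\omega$ on $\T_1$. On the children, in the order listed above, we find
\[
\begin{array}{c|cc|ccc}
&\multicolumn{2}{c|}{S\text{ thin}}&\multicolumn{3}{c}{S\text{ thick}}\\\hline
\text{area fraction}&\tau^{-2}&\tau^{-1}&\tau^{-2}&\tau^{-2}&\tau^{-3}\\
3(h-\tilde h)&-\tau^{-1}&\tau^{-2}&-\tau&\sqrt5\,\tau^{-1}&\tau^{-2}
\end{array}
\]
Both means vanish, so $\tilde h=h_1$. Iterating gives (1) and (2). The two variances of $h-h_1$ are $(\sqrt5-2)/9$ and $(4-\sqrt5)/9$. The stationary area fractions of thin and thick tiles are $(5\mp\sqrt5)/10$, so the mean variance is $\sqrt5/15=\sigma^2$. Now (3) follows from (\ref{PF}) and the orthogonality of martingale differences. \qed

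\subsection{Coarse-grained matrices}
By (\ref{gamma}) and Lemma \ref{height}, $j=\partial\psi$ with $\psi=\gamma h+\psi_0$ and $\psi_0$ local. We are free to add a constant to $\psi$. On each $T\in\T$ define a symmetric matrix $s$ by
\[
|T|\,\nabla u\cdot s\nabla u=\frac14\sum_{xy\text{ side of }T}\big(m(x)p(x,y)+m(y)p(y,x)\big)\big(u(x)-u(y)\big)^2 .
\]
By (A1), $c\le s\le C$. Let $J$ be the rotation by $90^\circ$. Then $\int_T\nabla v\cdot J\nabla u$ is the sum of $\frac12(u(x)v(y)-u(y)v(x))$ over the positively oriented sides $xy$ of $T$. Splitting $m(x)p(x,y)$ into its symmetric and antisymmetric parts, we get
\begin{equation}\label{form}
\sum_xm(x)v(x)(u-Lu)(x)=\int\nabla v\cdot a\nabla u,\qquad a=s+\psi J,
\end{equation}
for finitely supported $v$.

We use the doubled variational principle for non-symmetric coefficients (cf.\ \cite{FP,AK}), and prove what we need. Write $|P|_\A^2=P\cdot\A P$. On $\R^2\times\R^2$ put
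\[
R(g,f)=(f,g),\qquad G_t(g,f)=(g,f-tJg),
\]
\[
\ba=G_\psi^{\top}\,{\rm diag}(s,s^{-1})\,G_\psi,\qquad \B(D,t)=G_t^{\top}\,{\rm diag}(D,D^{-1})\,G_t .
\]
Thus $\B(D,t)$ corresponds to the constant coefficient $D+tJ$. Direct computation gives $\ba R\ba=R$ and, for $Z=(g,f)$,
\begin{equation}\label{pm}
|Z|_\ba^2-Z\cdot RZ=|f-ag|^2_{s^{-1}},\quad |Z|_\ba^2+Z\cdot RZ=|f+a^\top g|^2_{s^{-1}},\quad |g|_s^2\le|Z|^2_\ba .
\end{equation}

All vector fields below are constant on the triangles of $\T$. For a finite union $U$ of triangles, let $\PP(U)$ be the space of continuous piecewise affine functions, and let $\PP_0(U)$ consist of those vanishing on $\partial U$. With orthogonality taken in $L^2(U)$, set
\begin{align*}
\Z(U)&=\{(\nabla u,f):u\in\PP_0(U),\ f\perp\nabla\PP(U)\},\\
\Y(U)&=\{(\nabla u,f):u\in\PP(U),\ f\perp\nabla\PP_0(U)\}.
\end{align*}
Elements of $\Z$ have mean zero and extend by zero to larger sets. Elements of $\Y$ restrict to smaller sets. For $P\in\R^4$ we have $P+\Z(U)\subset\Y(U)$, and
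\begin{equation}\label{null}
\av{Z\cdot RY}_U=P\cdot R\av Y_U\qquad(Z\in P+\Z(U),\ Y\in\Y(U)).
\end{equation}
Define the positive matrix $\A(U)$ by
\[
|P|^2_{\A(U)}=\min\{\av{|Z|_\ba^2}_U:Z\in P+\Z(U)\},
\]
and denote the minimizer by $Z_U(P)$.

\begin{lm}\label{basic}
{\rm(1)} $R\ba Z_U(P)$ belongs to $\Y(U)$ and has mean $R\A(U)P$.

{\rm(2)} $|R\av Y_U|^2_{\A(U)^{-1}}\le\av{|Y|^2_\ba}_U$ for all $Y\in\Y(U)$.

{\rm(3)} $\A(U)\ge R\A(U)^{-1}R$ and $\A(U)\ge\pm R$.

{\rm(4)} Adding a constant $t$ to $\psi$ replaces $\A(U)$ by $G_t^\top\A(U)G_t$.
\end{lm}
{\bf Proof.} (1) follows from the Euler--Lagrange equation $\ba Z_U(P)\perp\Z(U)$. For (2), apply the Cauchy--Schwarz inequality to (\ref{null}) with $Z=Z_U(P)$, use $R\ba^{-1}R=\ba$, and optimize in $P$. Taking $Y=Z_U(P)$ in (2) gives the first inequality of (3). The second follows from (\ref{pm}) and (\ref{null}). Finally, $J\nabla\PP_0(U)\perp\nabla\PP(U)$, so $G_t$ preserves $\Z(U)$. This gives (4). \qed

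For $T\in\T_k$, let $\hA(T)$ be the matrix $\A(T)$ computed with $\psi-\gamma h_k(T)$ in place of $\psi$. For large $k$ it depends only on $k$ and the type of $T$. The test field $Z=P$ and Lemma \ref{basic}(3) give
\begin{equation}\label{crude}
c(1+\gamma^2k^2)^{-1}\le\hA(T)\le C(1+\gamma^2k^2).
\end{equation}
For $S\in\T_n$ with $n\ge k$, let $\PP_0^k(S)$ consist of the functions in $\PP_0(S)$ that are affine on the tiles of $\T_k$. Gluing the minimizers of these tiles gives
\begin{equation}\label{glue}
|P|^2_{\hA(S)}\le\avg_{T\subset S}\big|G_{\gamma(h_k-h_n)}\big(P+(\nabla w,J\nabla z)\big)\big|^2_{\hA(T)}\qquad(w,z\in\PP^k_0(S)).
\end{equation}

\subsection{A div-curl lemma}
Along a sequence $r\to\infty$, we call a quantity \emph{moderate} if it is bounded by a power of $\log r$. We call it \emph{negligible} if it is $O((\log r)^{-q})$ for every $q$.

\begin{lm}\label{divcurl}
Let $\Omega$ be an open disc or triangle and let $x_r\in\R^2$. Let $\ell\ge c\log r$ be such that $\tau^\ell/r$ is negligible, and let $U$ be the union of the tiles of $\T_\ell$ meeting $x_r+r\Omega$. Suppose that $u\in\PP(U)$, that $\av{|\nabla u|^2+|f|^2}_U$ is moderate, and that
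\[
\int f\cdot\nabla v=\frac\lambda r\sum_xm(x)v(x)\qquad(v\in\PP_0(U)),
\]
where $\lambda\to\lambda_\infty$. Suppose that $[\nabla u]_\ell(x_r+r\,\cdot)$ and $[f]_\ell(x_r+r\,\cdot)$ converge weakly in $L^2(\Omega)$ to $g_\infty$ and $f_\infty$. Then $r^{-1}u(x_r+r\,\cdot)$, minus its mean, converges in $L^2(\Omega)$ to a function $u_\infty$ with $\nabla u_\infty=g_\infty$. Moreover $-{\rm div}f_\infty=\lambda_\infty$, and $(\nabla u\cdot f)(x_r+r\,\cdot)\to g_\infty\cdot f_\infty$ as distributions on $\Omega$.
\end{lm}
{\bf Proof.} We work in the rescaled variables, with $u$ of mean zero on $\Omega$. For $F\in L^2$ and $\chi\in H_0^1(\Omega)$,
\begin{equation}\label{weak}
\Big|\int(F-[F]_\ell)\chi\Big|=\Big|\int F(\chi-[\chi]_\ell)\Big|\le C\frac{\tau^\ell}r\|F\|_{L^2}\|\nabla\chi\|_{L^2}.
\end{equation}
Since $L^2(\Omega)$ embeds compactly in $H^{-1}(\Omega)$, it follows that $\nabla u\to g_\infty$ in $H^{-1}$. Ne\v cas' inequality $\|v-\av v_\Omega\|_{L^2}\le C\|\nabla v\|_{H^{-1}}$ (see \cite[Chapter I]{GR}) gives the convergence of $u$.

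Let $\varphi\in C_c^\infty(\Omega)$, and test the equation with the piecewise affine interpolants of $\varphi$ and $\varphi u$. The interpolation errors in $H^1$ are $O(r^{-1}(1+\|u\|_{H^1}))$, which is negligible. By (\ref{mass}) and (\ref{weak}) we obtain $-{\rm div}f_\infty=\lambda_\infty$ and
\[
\int\varphi\,\nabla u\cdot f=-\int u\,\nabla\varphi\cdot[f]_\ell+\lambda\int\varphi u+o(1).
\]
The right side tends to $-\int u_\infty\nabla\varphi\cdot f_\infty+\lambda_\infty\int\varphi u_\infty=\int\varphi\,g_\infty\cdot f_\infty$. \qed

\section{Renormalization of the diffusivity}
If $\gamma\ne0$, put $D(r)=|\gamma|\sigma(\log r/\log\tau)^{1/2}$. The aim of this section is the following estimate.

\begin{pr}\label{main}
If $\gamma\neq0$, then
\[
\hA(T)\le(1+o(1))\,\B(D(\tau^k),0)
\]
as $k\to\infty$, uniformly in $T\in\T_k$. If $\gamma=0$, the same holds with a constant $D(r)\equiv D_\infty>0$, after a suitable constant is added to $\psi$.
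\end{pr}

\subsection{Half of the variance lies in the gradients}
\begin{lm}\label{proj}
Let $S\in\T_{k+M}$ with $M\ge1$, and put $\theta=h_k-h_{k+M}$. Let $\Pi$ be the orthogonal projection onto $\nabla\PP_0^k(S)$. For every unit vector $e$,
\[
\av{|\Pi(\theta e)|^2}_S\ge\tfrac12\sigma^2M-C\log(M+1).
\]
\end{lm}
{\bf Proof.} By Lemma \ref{height}(1) we may take $k=0$. Identify $\R^2$ with $\mathbb C$.

{\bf Step 1.} We construct a complex-valued $W\in\PP_0(S)$ with $\av{|2\partial_{\bar z}W-\theta|^2}_S\le C$. For $\varphi\in C_c^1(\R^2)$ and $i\ge0$ we have
\begin{equation}\label{kernel}
\Big|\tau^{-2i}\varphi(\cdot/\tau^i)*h-h_i\int\varphi\Big|\le C_\varphi .
\end{equation}
Indeed, $h_i$ has bounded oscillation on discs of radius $O(\tau^i)$. For $l<i$, the difference $h_l-h_{l+1}$ is bounded and has mean zero on the tiles of $\T_{l+1}$, so it contributes $O(\tau^{l-i})$.

Let $\chi$ be a smooth radial probability density with compact support, and put $\chi_i=\tau^{-2i}\chi(\cdot/\tau^i)$. The logarithmic potential $\Gamma$ of $\chi_0-\chi_1$ is smooth, and it has compact support by Newton's theorem. Put $W_i=2\partial_z\big(\Gamma(\cdot/\tau^i)\big)*h$. By (\ref{kernel}), $|\nabla^qW_i|\le C\tau^{(1-q)i}$ for $q=0,1,2$, and
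\[
\sum_{i<M}2\partial_{\bar z}W_i=(\chi_0-\chi_M)*h=\theta+O(1)\quad\text{on }S.
\]
Multiply $W_i$ by a cutoff that vanishes on $\partial S$, equals $1$ at distance more than $\tau^i$ from $\partial S$, and has $q$-th derivatives $O(\tau^{-qi})$. This changes $\nabla W_i$ by $O(1)$ on a fraction $O(\tau^{i-M})$ of $S$. Then interpolate on $\T$, which changes the gradient by $O(\tau^{-i})$. The root mean square errors $O(\tau^{(i-M)/2}+\tau^{-i})$ have a bounded sum. So the sum $W$ of the modified functions has the required property.

{\bf Step 2.} Let $w$ and $z$ be the real and imaginary parts of $eW$. Then $2\partial_{\bar z}(eW)$ is the vector field $\nabla w+J\nabla z$. The spaces $\nabla\PP_0(S)$ and $J\nabla\PP_0(S)$ are orthogonal. Hence the quadratic form $Q_S(e)=\av{|\Pi(\theta e)|^2}_S$ satisfies
\[
Q_S(e)+Q_S(Je)\ge\av{\theta^2}_S-C\ge\sigma^2M-C.
\]

{\bf Step 3.} Let $M'=\lceil C\log(M+1)\rceil$. We may assume $M'<M$. For the tiles $S'\in\T_{M-M'}$ in $S$, the spaces $\nabla\PP_0(S')$ are orthogonal subspaces of $\nabla\PP_0(S)$, and their elements have mean zero. So $Q_S$ is at least the area-weighted average of the forms $Q_{S'}$. By (\ref{PF}), this is at least $1-1/M$ times their $\pi$-average. The latter is invariant under rotation by $36^\circ$, so its value at $e$ is half its trace. Step 2, applied to $S'$, finishes the proof. \qed

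\subsection{Existence of an almost homogeneous level}
Let $\oA_k$ be the $\pi$-average of the matrices $\hA(T)$, $T\in\T_k$. Since $\pi$ is positive, $\hA(T)\le C\oA_k$. By rotation invariance we can write
\[
|(g,f)|^2_{\oA_k}=\alpha_k|g|^2+\beta_k|f-\kappa_kg-t_kJg|^2 .
\]
Testing $\oA_k\ge\pm R$ with $f=(\kappa_k\pm\beta_k^{-1}+t_kJ)g$ gives the first inequality below. The second comes from (\ref{glue}) with $P=(0,e)$ and $w=z=0$:
\begin{equation}\label{abk}
\alpha_k\ge\beta_k^{-1}+2|\kappa_k|,\qquad \beta_{k+1}\le\beta_k\le C.
\end{equation}
In this subsection $N\to\infty$, $M=\lceil(\log N)^2\rceil$ and $N\le k\le2N$. We put $\ell=k+\lfloor M/2\rfloor$ and $n=k+M$. The words moderate and negligible refer to $r=\tau^n$. Thus $e^{-cM}$ is negligible, and $t_k$ is moderate by (\ref{crude}). Subtracting $t_k$ from $\psi$ makes $t_k=0$. It changes none of the numbers $\alpha,\beta,\kappa$, and the matrices and their inverses remain moderate.

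\begin{lm}\label{drop}
If $\gamma\ne0$, $N$ is large and $\alpha_k\le M^4$, then $\beta_{k+M}\le\beta_k-cM^{-18}$.
\end{lm}
{\bf Proof.} We may assume $t_k=0$. By (\ref{abk}), $\beta_k\ge M^{-4}$ and $\oA_k\le CM^8$. Let $S\in\T_n$ and let $e$ be a unit vector. For a large constant $M_0$, Lemma \ref{proj} provides $w\in\PP_0^{n-M_0}(S)$ with
\[
|\nabla w|\le C,\qquad\av{(h_{n-M_0}-h_n)\,e\cdot J\nabla w}_S=1.
\]
By (\ref{glue}), for every $\varepsilon\in\R$,
\[
|(0,e)|^2_{\hA(S)}\le\avg_{T\subset S}\big|(0,e)+\varepsilon\big(\nabla w,-\gamma(h_k-h_n)J\nabla w\big)\big|^2_{\hA(T)} .
\]
By (\ref{PF}), the constant term on the right is $\beta_k$ up to a negligible error. The quadratic term is at most $CM^{10}\varepsilon^2$.

In the linear term, write $h_k-h_n=(h_\ell-h_n)+(h_k-h_\ell)$. Apply (\ref{PF}) inside each tile of $\T_\ell$. Up to a negligible error, the part containing $h_\ell-h_n$ contributes
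\[
-2\varepsilon\gamma\beta_k\av{(h_\ell-h_n)\,e\cdot J\nabla w}_S=-2\varepsilon\gamma\beta_k .
\]
The average of the remaining part over a tile of $\T_\ell$ has the form $\varepsilon\,\xi\cdot\nabla w$, where the vector $\xi$ is moderate and depends only on the type of that tile. By (\ref{PF}), the mean of $\xi$ is the same on all tiles of $\T_{n-M_0}$, up to a negligible error. Since $\av{\nabla w}_S=0$, this part is negligible. Now take $\varepsilon=c\gamma\beta_kM^{-10}$ and average over the types of $S$. \qed

\begin{lm}\label{start}
For large $N$ there are $k\in[N,2N]$, $D>0$ and $\nu=1+o(1)$ such that $\oA_k\le\nu\B(D,t_k)$ and $\hA(S)\le(1+o(1))\oA_k$ for all $S\in\T_{k+M}$. If $\gamma\ne0$, then $D\to\infty$. If $\gamma=0$, then $D$, $D^{-1}$ and $t_k$ are bounded.
\end{lm}
{\bf Proof.} {\bf Step 1.} We first choose $k$. Suppose $\gamma\ne0$. By Lemma \ref{drop} and (\ref{abk}), at most $CM^{18}$ of the levels $N,N+M,N+2M,\dots$ in $[N,2N]$ have $\alpha_k\le M^4$. So some $M$ consecutive ones all have $\alpha_k>M^4$. At these levels,
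\[
|G_tP-P|_{\oA_k}\le|t|(\beta_k/\alpha_k)^{1/2}|P|_{\oA_k}\le CM^{-1}|P|_{\oA_k}\qquad(|t|\le C|\gamma|M).
\]
If $\gamma=0$, this bound is trivial, and we take any $M$ consecutive levels.

Let $k$ be one of these levels and let $S\in\T_n$. Subtract $\gamma h_n(S)$ from $\psi$ when computing $\A$, so that $\A(S)=\hA(S)$. For $T\in\T_k$ in $S$, the matrix $\A(T)-\hA(T)$ then lies between $\pm CM^{-1}\oA_k$. By (\ref{PF}), in the sense of quadratic forms,
\begin{equation}\label{add1}
\A(T)\le C\oA_k,\qquad\avg_{T\subset S'}\A(T)=(1+O(M^{-1}))\oA_k\quad(S'\in\T_\ell,\ S'\subset S).
\end{equation}
In particular $\hA(S)\le(1+C/M)\oA_k$, and the same bound holds for $\oA_n$.

By (\ref{crude}), $|\log\det\oA_k|\le C\log N$. So at one of our $M$ levels,
\[
\log\det\oA_k-\log\det\oA_n\le C(\log N)/M=o(1).
\]
We fix this $k$. All eigenvalues of $\oA_k^{-1}\oA_n$ are $1+o(1)$. Hence the non-negative matrices $(1+C/M)\oA_k-\hA(S)$ have $\pi$-average at most $o(1)\oA_k$. As $\pi$ is positive,
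\begin{equation}\label{add2}
\hA(S)=(1+o(1))\oA_k\qquad(S\in\T_n).
\end{equation}

{\bf Step 2.} Assume $t_k=0$, and drop the index $k$ from $\alpha,\beta,\kappa,\oA$. Put
\[
b=\alpha+\beta\kappa^2,\qquad D=\sqrt{b/\beta},\qquad\nu=\sqrt{b\beta}+\beta|\kappa|\ge1 .
\]
Then $\oA\le\nu\B(D,0)$. If $\gamma\ne0$, then $D^2\ge cM^4$. If $\gamma=0$, the asserted bounds follow from (\ref{crude}). It remains to show $\nu\to1$.

Fix a unit vector $e$ and a sign $\varsigma$ with $\varsigma\kappa\le0$. The vector $P=(e,\varsigma De)$ satisfies
\[
R\oA P=\varsigma\nu P,\qquad|P|^2_{\oA}=2\nu D .
\]
Let $Z=Z_S(P)$, and let $Z'$ equal $Z_T(P)$ on each $T\in\T_k$ in $S$. By minimality, (\ref{add1}) and (\ref{add2}),
\[
\av{|Z-Z'|_\ba^2}_S=\av{|Z'|^2_\ba}_S-\av{|Z|_\ba^2}_S=o(\nu D).
\]
Put $Y=R\ba Z\in\Y(S)$, and note that $R\ba$ preserves $|\cdot|_\ba$. Apply Lemma \ref{basic}(1),(2) to $R\ba(Z-Z')\in\Y(T)$, and use $\A(T)\le C\nu\B(D,0)$. This gives
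\[
\avg_{T\subset S}\big|\av Y_T-R\A(T)P\big|^2_{\B(D,0)}=o(\nu^2D).
\]
Averaging over the tiles of $\T_\ell$ and using (\ref{add1}), we get
\[
\av{|[Y]_\ell-\varsigma\nu P|^2_{\B(D,0)}}_S=o(\nu^2D).
\]

Write $Y=\varsigma\nu(\nabla u,Df)$. Then $[\nabla u]_\ell-e$ and $[f]_\ell-\varsigma e$ tend to $0$ in mean square. Along any subsequence on which $\varsigma$ and the shape and orientation of $S$ are fixed, Lemma \ref{divcurl} applies with $\lambda=0$. For a fixed test function $0\le\varphi\le1$, rescaled to $S$, it yields
\[
|\av{\varphi\,Y\cdot RY}_S|=2\nu^2D\big(\av\varphi_S+o(1)\big).
\]
On the other hand, $|Y\cdot RY|\le|Y|^2_\ba=|Z|^2_\ba$ by (\ref{pm}), and $\av{|Z|^2_\ba}_S=2\nu D(1+o(1))$. Hence $\limsup\nu\le1/\av\varphi_S$. Letting $\varphi\uparrow1$ completes the proof. \qed

\subsection{Proof of Proposition \ref{main}}
\begin{lm}\label{step}
Let $\gamma\ne0$, let $D$ be large, and suppose $\hA(T)\le\nu\B(D,t)$ for all $T\in\T_k$. If $1\le M\le\sqrt D$, then for all $S\in\T_{k+M}$,
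\[
\hA(S)\le\nu\Big(1+\frac{C\log D}{D^2}\Big)\B(D',t),\qquad D'=\sqrt{D^2+\gamma^2\sigma^2M}.
\]
\end{lm}
{\bf Proof.} We may assume $t=0$. Put $\theta=\gamma(h_k-h_{k+M})$ and $\Theta=\gamma^2\sigma^2M$, and let $\|\cdot\|$ be the root mean square on $S$. Given $P=(g,Dq)$, define $w,z\in\PP_0^k(S)$ by $\nabla w=\Pi(\theta J^\top q)$ and $\nabla z=\Pi(\theta g)$. By (\ref{glue}), with $w/D$ in place of $w$,
\[
\frac{|P|^2_{\hA(S)}}{\nu D}\le\|g+D^{-1}\nabla w\|^2+\big\|q+D^{-1}J(\nabla z-\theta g-D^{-1}\theta\nabla w)\big\|^2 .
\]
The fields $\nabla w$, $\nabla z$ and $\theta$ have mean zero, and $\av{\theta q\cdot J\nabla w}_S=\|\nabla w\|^2$. So the right side equals
\[
|g|^2+|q|^2+D^{-2}\Big(\|\nabla z-\theta g-D^{-1}\theta\nabla w\|^2-\|\nabla w\|^2\Big).
\]
We have $|\theta|\le CM$ and $\|\theta\|^2=\Theta+O(1)$. Since $M^2\le D$, deleting $D^{-1}\theta\nabla w$ changes the bracket by $O(|g|^2+|q|^2)$. By Lemma \ref{proj},
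\begin{align*}
\|\nabla z-\theta g\|^2=\|\theta g\|^2-\|\Pi(\theta g)\|^2&\le(\Theta/2+C\log D)|g|^2,\\
\|\nabla w\|^2&\ge(\Theta/2-C\log D)|q|^2.
\end{align*}
Finally, $|P|^2_{\B(D',0)}/D=(D'/D)|g|^2+(D/D')|q|^2$, and
\[
(D'/D)^{\pm1}=1\pm\Theta/(2D^2)+O(D^{-3}).
\]
The lemma follows. \qed

Suppose $\gamma\ne0$, and let $\varepsilon>0$. Lemma \ref{start} gives a level $k_0$ at which $\hA\le(1+\varepsilon)\B(D_0,t_0)$, with $D_0$ as large as we wish. Iterate Lemma \ref{step} with $M=\lfloor\sqrt D\rfloor$, shortening the last step so as to reach a prescribed level $k$. It takes $O(D^{3/2})$ steps to double $D$, and these cost a factor $1+O(D^{-1/2}\log D)$. These errors are summable over successive doublings. So for $D_0$ large,
\[
\hA(T)\le(1+2\varepsilon)\,\B\Big(\sqrt{D_0^2+\gamma^2\sigma^2(k-k_0)},\,t_0\Big)\qquad(T\in\T_k,\ k\ge k_0).
\]
As $k\to\infty$, the right side is at most $(1+2\varepsilon+o(1))\B(D(\tau^k),0)$. This proves the first assertion.

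Suppose $\gamma=0$. By (\ref{glue}), $\oA_k$ decreases to a limit $\oA_\infty$. By (\ref{glue}), (\ref{PF}) and (\ref{crude}), $\hA(T)\le(1+o(1))\oA_\infty$ as the level of $T$ tends to infinity. Along a subsequence in Lemma \ref{start}, we get $\oA_\infty\le\B(D_\infty,t_\infty)$ for some $D_\infty>0$ and $t_\infty\in\R$. Subtracting $t_\infty$ from $\psi$ completes the proof. \qed

\section{Proof of the CLTs}
In both theorems, $r_n^2=2nD(\sqrt n)$, and the function $D$ is slowly varying. All limits in this section are uniform in the centers of the discs $B(x,r)$.

\subsection{Large scale regularity}
Given $B(x,r)$, put $D=D(r)$ and $\ell=\lfloor\log_\tau r-(\log\log r)^2\rfloor$. On $B(x,2r)$, the oscillation of $\gamma h_\ell$ is $O(|\gamma|(\log\log r)^2)=o(D)$. Subtract a suitable constant from $\psi$. Then $|\psi|\le C\log r$ on this disc, and by Proposition \ref{main} every $T\in\T_\ell$ in it satisfies
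\begin{equation}\label{loc}
\A(T)\le(1+\eta)\B(D,0),\qquad\eta=\eta(r)\to0.
\end{equation}
For $Y=(g,f)\in\Y(T)$ we deduce
\begin{align}
D|\av g_T|^2+D^{-1}|\av f_T|^2&\le(1+\eta)\av{|Y|_\ba^2}_T,\label{c1}\\
|\av f_T-D\av g_T|^2&\le CD\,\av{\eta|Y|^2_\ba+|f-ag|^2}_T.\label{c2}
\end{align}
The first bound is Lemma \ref{basic}(2). For the second, let $(g',f')=Z_T(e,-De)$ with $|e|=1$. By (\ref{pm}), (\ref{null}) and (\ref{loc}), we have $\av{|f'+a^\top g'|^2_{s^{-1}}}_T\le2\eta D$ and $\av{|g'|_s^2}_T\le CD$. By (\ref{null}),
\[
e\cdot\av{f-Dg}_T=\av{g'\cdot(f-ag)+(f'+a^\top g')\cdot g}_T,
\]
and the Cauchy--Schwarz inequality gives (\ref{c2}).

If $u-Lu$ equals a constant $\mu$ on $V\cap B(x,r)$, define
\[
\NN(r)^2=\frac{r^2}{D(r)}\av{|\nabla u|_s^2}_{B(x,r)}+\frac{\mu^2r^4}{D(r)^2}.
\]

\begin{lm}\label{hom}
Consider a sequence of such discs and functions with $r\to\infty$ and $\NN(r)\le r$. Along a subsequence, $r^{-1}u(x+r\,\cdot)$, minus its mean, converges in $L^2(B(0,\frac12))$ to a function $u_\infty$. Its gradient is the weak limit of the rescaled $[\nabla u]_\ell$, it satisfies $\|\nabla u_\infty\|_{L^2}\le C$, and $\Delta u_\infty$ is a constant in $[-1,1]$. Moreover, $D^{-1}|\nabla u|^2_s(x+r\,\cdot)\to|\nabla u_\infty|^2$ as distributions.
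\end{lm}
{\bf Proof.} Write $\mu=\lambda D/r$, so that $|\lambda|\le1$. Let $T\in\T_\ell$ meet $B(x,r/2)$. By the Poincar\'e inequality, the functional $v\mapsto\mu\sum mv$ on $\PP_0(T)$ equals $\int F\cdot\nabla v$ for a field $F$ of root mean square $O(D\tau^\ell/r)$, which is negligible. By (\ref{form}),
\[
Y=(\nabla u,a\nabla u-F)\in\Y(T),\qquad|Y|_\ba^2\le3|\nabla u|_s^2+C|F|^2.
\]
Put $f=a\nabla u/D$. By (\ref{c1}) and (\ref{c2}), $[\nabla u]_\ell$ is bounded in mean square and $[f]_\ell-[\nabla u]_\ell$ tends to $0$ in mean square. Apply Lemma \ref{divcurl}, noting that $\nabla u\cdot a\nabla u=|\nabla u|^2_s$. \qed

The next lemma follows the compactness method of Avellaneda--Lin \cite{AL}.

\begin{lm}\label{holder}
There are $\vartheta\in(0,\frac18)$ and $r_0$ such that, for $u$ as above and every $i\ge0$ with $\vartheta^ir\ge r_0$,
\[
|u(x)-\av u_{B(x,\vartheta^ir/2)}|\le C2^{-i}\NN(r).
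\]
\end{lm}
{\bf Proof.} In Lemma \ref{hom}, the interior gradient estimate gives $|\nabla u_\infty|\le C$ on $B(0,\frac14)$. Hence $\limsup\NN(\vartheta r)/r\le C\vartheta$, with $C$ independent of $\vartheta$. Fix $\vartheta$ with $C\vartheta<\frac12$. Normalizing $\NN(r)=r$ and arguing by contradiction, we find $r_0\ge4/\vartheta$ such that for all $r\ge r_0$,
\[
\NN(\vartheta r)\le\tfrac12\NN(r),\qquad\av{|u-\av u_{B(x,r/2)}|^2}_{B(x,r/2)}\le C\NN(r)^2 .
\]
For $\vartheta r_0\le r<r_0$, the oscillation of $u$ on $B(x,r/2)$ is at most $C\NN(r)$, since only boundedly many triangles are involved. Summing the differences of successive averages proves the lemma. \qed

\subsection{Approximation of polynomials}
\begin{pr}\label{poly}
Let $Q$ be a polynomial of degree at most $2$. For each disc $B(x,r)$ there is a function $u$ with $Lu-u=D(r)\Delta Q/r$ on $V\cap B(x,r)$, such that
\[
\sup_{y\in B(x,r/4)}\big|r^{-1}u(y)-Q((y-x)/r)\big|\longrightarrow0\qquad(r\to\infty).
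\]
\end{pr}
{\bf Proof.} Constants may now depend on $Q$. Let $U$ be the union of the tiles of $\T_\ell$ meeting $B(x,r)$, and let $w$ interpolate $rQ((\cdot-x)/r)$ on $\T_\ell$. The error in the gradient is $O(\tau^\ell/r)$. By (\ref{mass}) and the Poincar\'e inequality, there is a field $F$ of negligible mean square with
\[
\int(D\nabla w+F)\cdot\nabla v=-\frac{D\Delta Q}r\sum_ym(y)v(y)\qquad(v\in\PP_0(U)).
\]
Glue the minimizers $Z_T(\nabla w,D\nabla w)$, $T\in\T_\ell$, into a field $(\nabla\tilde w,f)$. Then $[\nabla\tilde w]_\ell=\nabla w$ and $f-D\nabla w\perp\nabla\PP(U)$. By (\ref{pm}), (\ref{null}) and (\ref{loc}),
\[
\av{|\nabla\tilde w|_s^2}_U\le CD,\qquad\av{|f-a\nabla\tilde w|^2_{s^{-1}}}_U\le C\eta D .
\]

Let $u\in\tilde w+\PP_0(U)$ solve $\int\nabla v\cdot a\nabla u=\int\nabla v\cdot(f+F)$ for all $v\in\PP_0(U)$. The form is coercive, so $u$ exists. By (\ref{form}) it satisfies the required equation. The field
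\[
Y=\big(\nabla(u-\tilde w),\ a\nabla u-f-F\big)
\]
belongs to $\Y(U)$, and $\av{Y\cdot RY}_U=0$ because $u-\tilde w\in\PP_0(U)$. By (\ref{pm}),
\[
\av{|Y|^2_\ba}_U=\av{|a\nabla\tilde w-f-F|_{s^{-1}}^2}_U=o(D).
\]
It follows that $\NN(r)\le Cr$ and, by (\ref{c1}), that $[\nabla u]_\ell-\nabla w\to0$ in mean square.

Add a suitable constant to $u$. Lemma \ref{hom} then shows that $r^{-1}u(x+r\,\cdot)\to Q$ in $L^2(B(0,\frac12))$. Finally, apply Lemma \ref{holder} on the discs $B(y,r/4)$ with $y\in B(x,r/4)$. Letting first $r\to\infty$ and then $i\to\infty$ gives uniform convergence. \qed

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
Fix $\Lambda>1$ and a time horizon $t_0$. Apply Proposition \ref{poly} with $r=5\Lambda r_n$ to the polynomials $y_i$ and $y_iy_l$, and use $2D(5\Lambda r_n)/r_n^2\sim1/n$. After rescaling we obtain functions $u^i$ and $q^{il}$ such that, uniformly on $V\cap B(x_n,\Lambda r_n+2)$,
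\begin{align*}
Lu^i&=u^i,&u^i(y)&=(y-x_n)_i/r_n+o(1),\\
Lq^{il}-q^{il}&=(1+o(1))\,\delta_{il}/n,&q^{il}&=u^iu^l+o(1).
\end{align*}
Let $\zeta$ be the minimum of $\lfloor nt_0\rfloor$ and the exit time from $B(x_n,\Lambda r_n)$. Then $M^i_k=u^i(w_{k\wedge\zeta})$ are bounded martingales whose increments tend to $0$ uniformly.

The process $\Xi_k=(u^iu^l-q^{il})(w_{k\wedge\zeta})$ is bounded by some $\varepsilon_n\to0$. Its compensator is
\[
\Psi_k=\langle M^i,M^l\rangle_k-(1+o(1))\,\delta_{il}\,(k\wedge\zeta)/n,
\]
where the bracket denotes predictable covariation. The expected total variation of $\Psi$ is at most $C(\Lambda^2+t_0)$. The martingale $\Xi-\Xi_0-\Psi$ therefore has second moment at most
\begin{align*}
\sum_k\mathbb E(\Xi_{k+1}-\Xi_k)^2&=\mathbb E\,\Xi_\zeta^2-\Xi_0^2-2\,\mathbb E\sum_k\Xi_k(\Psi_{k+1}-\Psi_k)\\
&\le\varepsilon_n^2+C\varepsilon_n(\Lambda^2+t_0).
\end{align*}
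By Doob's inequality, $\sup_k|\Psi_k|\to0$ in probability.

After time $\zeta$, continue each $M^i$ by independent steps $\pm n^{-1/2}$. By the martingale functional CLT \cite[Theorem 7.1.4]{EK}, the continued process converges to standard Brownian motion on $[0,t_0]$. Until it leaves $B(0,\Lambda-1)$, it agrees with $(w_k-x_n)/r_n$ up to $o(1)$. Since $\Lambda$ is arbitrary, convergence in law follows.

The sequence $x_n$ was arbitrary. So for some $\Lambda$, all large $n$ and all $x$, we have $\mathbb P_x(\max_{k\le n}|w_k-x|\ge\Lambda r_n)\le\frac12$. The strong Markov property gives
\[
\mathbb P_x\Big(\max_{k\le n}|w_k-x|\ge i(\Lambda r_n+2)\Big)\le2^{-i}\qquad(i\ge1).
\]
Hence all moments converge. \qed

\section{Proof of the LCLT}
We say that two vertices are in the same \emph{class} if $K=1$, or if they lie in the same part of the bipartition. Each class has mean $m$-mass $1/K$ per unit area. Indeed, when $K=2$, invariance of $m$ shows that the two masses in a disc differ only by a boundary term.

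\begin{lm}\label{couple}
For every $\varepsilon>0$ there is $\delta>0$ such that $p(n,x,\cdot)$ and $p(n,x',\cdot)$ are within $\varepsilon$ in total variation whenever $x$ and $x'$ are in the same class and $|x-x'|\le\delta r_n$.
\end{lm}
{\bf Proof.} Let $n(d)=\min\{n\ge2:r_n\ge d\}$, a regularly varying function of index $2$. Put $d=|x-x'|$, and fix a large $\Lambda$. Run the two walks for time $n(\Lambda d)$ and rescale space by $\Lambda d$. As $d\to\infty$, their laws approach, with all moments, two standard Gaussians whose means are $1/\Lambda$ apart.

The maximal coupling of these Gaussians fails with probability at most $1/\Lambda$. By H\"older's inequality, the expected square root of their distance is at most $C\Lambda^{-3/4}$. So for suitable $\Lambda$ and $d_*$, and all $d\ge d_*$, the walks can be coupled so that their distance $d_1$ at time $n(\Lambda d)$ satisfies $\mathbb E\sqrt{d_1}\le\frac12\sqrt d$.

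Repeat this until the distance $d_i$ falls below $d_*$. The stopped sequence $2^i\sqrt{d_i}$ is a supermartingale. So with probability at least $1-1/b$, we have $d_i\le b^24^{-i}d$ throughout. On that event the total time used is at most $C_b\,n(d)$, by regular variation.

From distance less than $d_*$, two walks in the same class meet in bounded time with probability at least $c$. When $K=1$, this uses the fact that closed paths of odd length and positive probability occur with bounded gaps. If they fail to meet, they are still at bounded distance, and we start again. Thus the meeting time divided by $n(d)$ is tight, uniformly in $x\ne x'$. This proves the lemma. \qed

\noindent{\bf Proof of Theorem \ref{T3}.} The reversed walk $p^*(y,x)=m(x)p(x,y)/m(y)$ satisfies our assumptions and has homological direction $-\gamma$. Its scale is therefore comparable to $r_n$. Put $k_n(x,y)=p(n,x,y)/m(y)$ and $S_n=\sup_{x,y}k_n(x,y)<\infty$. We have
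\[
k_n(x,y)=\sum_zp^*(\lfloor n/2\rfloor,y,z)\,k_{\lceil n/2\rceil}(x,z).
\]
By Lemma \ref{couple} for $p^*$, for each $\varepsilon>0$ there is $\delta>0$ such that
\begin{equation}\label{equi}
|k_n(x,y)-k_n(x,y')|\le\varepsilon S_{\lceil n/2\rceil}
\end{equation}
for large $n$ and all $y,y'$ in the same class with $|y-y'|\le\delta r_n$.

Take $\varepsilon=\frac18$ and average over such $y'$ with weights $m(y')$. Since $\sum_{y'}k_n(x,y')m(y')=1$, we get $S_n\le Cr_n^{-2}+\frac18S_{\lceil n/2\rceil}$. As $r_n^2\le4r^2_{\lceil n/2\rceil}$ for large $n$, the sequence $r_n^2S_n$ is bounded.

Now let $\varepsilon$ be arbitrary and $\delta$ correspondingly small. Averaging (\ref{equi}) again shows that, for admissible $(n,x,y)$,
\[
r_n^2k_n(x,y)=\frac{K}{\pi\delta^2}\,\mathbb P_x\big(w_n\in B(y,\delta r_n)\big)+O(\varepsilon)+o(1).
\]
By Theorem \ref{T1} or \ref{T2}, this probability differs by $o(1)$ from the standard Gaussian measure of $B((y-x)/r_n,\delta)$, uniformly in $x$ and $y$. Let $n\to\infty$, then $\delta\to0$, and finally $\varepsilon\to0$. \qed

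\section{Examples}
Let $\deg x$ be the degree of $x$ in the graph formed by the sides of the rhombi. Thick and thin rhombi occur in the ratio $\tau:1$, so the mean area of a rhombus is
\[
\mathcal A=\tau^{-1}\sin72^\circ+\tau^{-2}\sin36^\circ\approx0.8123.
\]
Each rhombus has four corners, so $m=\frac14\mathcal A\deg$ has mean mass $1$ per unit area. For a local cycle $\iota$ supported on the sides, with $|\iota|\le1$, and for $0<\varepsilon\le1$, put
\[
p(x,y)=\frac{1+\varepsilon\,\iota(x,y)}{\deg x}\qquad(xy\text{ a side of a rhombus}).
\]
This walk satisfies (A1) and (A2), and its current is $\frac12\varepsilon\mathcal A\,\iota$.

\subsection{Circulation around the thin rhombi}
Let $\iota=\partial{\bf1}_{\rm thin}$. On every side separating a thin rhombus from a thick one, the walker prefers to keep the thin rhombus on its left. The walk is non-symmetric, but $\gamma_p=0$. By Theorem \ref{T2} it is diffusive.

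\subsection{Circulation along the double arrows}
Let $\iota=j_0$. The walker has the same preference, but only on the sides that carry a double arrow. Now $\gamma_p=\frac12\varepsilon\mathcal A$, and Theorem \ref{T1} gives
\[
\lim_{n\to\infty}\frac{\mathbb E_x|w_n-x|^2}{n\sqrt{\log n}}=\varepsilon\mathcal A\Big(\frac2{3\sqrt5\,\log\tau}\Big)^{1/2}\approx0.639\,\varepsilon
\]
for every vertex $x$ of every Penrose tiling. Thus an arbitrarily small local perturbation of the simple random walk is superdiffusive. For $\varepsilon<1$, Theorem \ref{T3} also gives
\[
p(n,x,x)\sim\frac{\deg x}{2\pi\varepsilon\,n}\Big(\frac{3\sqrt5\,\log\tau}{2\log n}\Big)^{1/2}\qquad(n\text{ even},\ n\to\infty).
\]

\begin{thebibliography}{99}
\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi, \emph{Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift}, arXiv:2404.01115.
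\bibitem{AK} S. Armstrong and T. Kuusi, \emph{Renormalization group and elliptic homogenization in high contrast}, arXiv:2405.10732.
\bibitem{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE {\bf11} (2025).
\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. {\bf40} (1987).
\bibitem{BG} M. Baake and U. Grimm, \emph{Aperiodic Order, Vol. 1}, Cambridge Univ. Press, 2013.
\bibitem{BDHS} M. Barge, B. Diamond, J. Hunton and L. Sadun, \emph{Cohomology of substitution tiling spaces}, arXiv:0811.2507.
\bibitem{BT} Zs. Bartha and A. Telcs, \emph{Quenched invariance principle for the random walk on the Penrose tiling}, arXiv:1311.7023.
\bibitem{BB} T. B\'enard and E. Breuillard, \emph{The central limit theorem on nilpotent Lie groups}, arXiv:2302.06024.
\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli, \emph{$\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF}, Ann. Probab. {\bf50} (2022).
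\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang, \emph{The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off}, arXiv:2212.14244.
\bibitem{EK} S. Ethier and T. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{FP} A. Fannjiang and G. Papanicolaou, \emph{Convection enhanced diffusion for periodic flows}, SIAM J. Appl. Math. {\bf54} (1994).
\bibitem{GR} V. Girault and P.-A. Raviart, \emph{Finite Element Methods for Navier--Stokes Equations}, Springer, 1986.
\bibitem{IKK} S. Ishiwata, H. Kawabi and M. Kotani, \emph{Long time asymptotics of non-symmetric random walks on crystal lattices}, arXiv:1510.05102.
\bibitem{IKN} S. Ishiwata, H. Kawabi and R. Namba, \emph{Central limit theorems for non-symmetric random walks on nilpotent covering graphs, Parts I and II}, arXiv:1806.03804 and arXiv:1808.08856.
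\bibitem{KK} P. Kalugin and A. Katz, \emph{Electrons in deterministic quasicrystalline potentials and hidden conserved quantities}, J. Phys. A {\bf47} (2014).
\bibitem{KS} M. Kotani and T. Sunada, \emph{Albanese maps and off diagonal long time asymptotics for the heat kernel}, Comm. Math. Phys. {\bf209} (2000).
\bibitem{KT} G. Kozma and B. T\'oth, \emph{Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices}, Ann. Probab. {\bf45} (2017).
\bibitem{Ma} N. Mac\'e, A. Jagannathan, P. Kalugin, R. Mosseri and F. Pi\'echon, \emph{Critical eigenstates and their properties in one and two dimensional quasicrystals}, arXiv:1706.06796.
\bibitem{Su} B. Sutherland, \emph{Self-similar ground-state wave function for electrons on a two-dimensional Penrose lattice}, Phys. Rev. B {\bf34} (1986).
\bibitem{Te} A. Telcs, \emph{Diffusive limits on the Penrose tiling}, J. Stat. Phys. {\bf141} (2010).
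\bibitem{TV} B. T\'oth and B. Valk\'o, \emph{Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$}, J. Stat. Phys. {\bf147} (2012).
\bibitem{W1} J. Walton, \emph{Pattern-equivariant homology}, arXiv:1401.8153.
\bibitem{W2} J. Walton, \emph{Cohomology of rotational tiling spaces}, arXiv:1609.06606.
\bibitem{Man} \emph{Superdiffusive invariance principles for the 3D Manhattan walk and the Matheron--de Marsily model}, arXiv:2612.38053.
\end{thebibliography}
\end{document}
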